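# Monodromy and isomonodromy of linear difference systems in the semiclassical limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the monodromy of the system $Y(x+\epsilon)=A(x)Y(x)$ as $\epsilon\to0$, where $A(x)$ is a matrix polynomial of any size and degree with a smooth spectral curve. Our main result is that every monodromy invariant is a convergent Laurent series, with constant coefficients, in quantities whose asymptotic expansions are the Voros symbols of the system. Conversely, for almost every curve each Voros symbol is the expansion of a rational function of the monodromy. We also find the long-time asymptotics of Borodin's isomonodromy action of $\mathbb Z^{m(n+1)-1}$ in terms of abelian functions of a slowly moving curve. The same results hold for Fuchsian differential systems of any rank.

## Introduction

Linear difference systems underlie the discrete Painlevé equations and the gap probabilities of many discrete models of random matrix type. Asymptotic questions about these objects lead to two problems. One is to describe the monodromy of a system with large coefficients. The other is to describe the outcome of a long sequence of monodromy preserving transformations. We treat both, for matrices of any size, when the spectral curve is smooth.

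Our equation is
$$
Y(z+1)=A(z)Y(z),\qquad A(z)=\rho z^n+A_1z^{n-1}+\dots+A_n, \tag{1}
$$
with $m\times m$ coefficients. Birkhoff [Bi] attached to it a periodic matrix $P(z)$, the monodromy matrix. Borodin [Bo] constructed a birational action $k\mapsto S_k$ of $\mathbb Z^{m(n+1)-1}$ on the coefficients which preserves $P$. By an *invariant* we mean a polynomial in the monodromy data which is unchanged by diagonal conjugation (see §1).

To make the coefficients large, put
$$
A^\epsilon(z)=\epsilon^{-n}A(\epsilon z),\qquad \epsilon\to+0 .
$$
Up to a scalar factor, this is the equation $Y(x+\epsilon)=A(x)Y(x)$. Its formal WKB solutions live on the spectral curve $\det(w-A(x))=0$. Continuation along a cycle $\gamma$ multiplies them by a formal series, the *Voros symbol*
$$
\hat V_\gamma(A,\epsilon)=e^{Z_\gamma/\epsilon}\,\chi_\gamma(A)\exp\bigl(\epsilon v_{\gamma,1}(A)+\epsilon^2v_{\gamma,2}(A)+\dots\bigr),\qquad Z_\gamma=-\oint_\gamma x\,\frac{dw}{w}. \tag{2}
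$$

Our main result (Theorem 4.1) concerns the neighborhood of any smooth spectral curve transversal to $w=0$. It says that every invariant $f$ has a convergent expansion
$$
f(A^\epsilon)=\sum_\gamma c_\gamma(f)\,X_\gamma(A,\epsilon),\qquad X_{\gamma+\gamma'}=X_\gamma X_{\gamma'},\qquad X_\gamma\sim\hat V_\gamma . \tag{3}
$$
The numbers $c_\gamma(f)$ depend neither on $A$ nor on $\epsilon$, and only finitely many terms exceed any given exponential order. In particular, off a locally finite set of walls, $\lim\epsilon\log|f(A^\epsilon)|$ exists, depends only on the curve, and is the real part of a period.

The second result (Theorem 4.4) inverts (3). For almost every curve, each $\hat V_\gamma$ is the asymptotic expansion of a ratio of two invariants. If all periods are purely imaginary, the sums (3) are finite and parametrize the monodromy data birationally by an algebraic torus.

The third result is the long-time behavior of the isomonodromy action. For $k$ of size $\epsilon^{-1}$, the spectral curve of $S_kA^\epsilon$ moves so that the real parts of its periods stay fixed. The matrix itself corresponds to an explicit point of the Jacobian (Theorem 5.1). In the direction of a curve with imaginary periods, the same description holds for $S_kA$ as $k\to\infty$, for every fixed generic $A$ (Theorem 5.2).

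In §6 we prove all of this for Fuchsian systems $\epsilon\,dY/dx=B(x)Y$ as well.

For differential equations of order two, formulas like (3) are the main output of the exact WKB method [V], [KT], [GMN1], [Al]; see [BF] for second order difference equations. In higher rank that method meets new Stokes lines [BeNR], [HKT]. The existence of monodromy coordinates with the asymptotics (2) is predicted there by the theory of spectral networks [GMN2], [HN]. The rigorous results that we know of concern Laplace transforms of the monodromy [Si], transport along noncritical paths [KNPS], [Mo], or special degenerations [ANXZ]. To our knowledge (3) was not known in general for any $m\ge3$. The picture of a monodromy space built near infinity from domains in tori is due to Gaiotto, Moore and Neitzke [GMN1] and to Kontsevich and Soibelman [KS].

The description of isomonodromy by slowly moving spectral curves goes back to Boutroux; see [Kr1], [Ka], and [EO] for curves with imaginary periods. The continuous limits in [Bo, §5] and [Kr2] have coefficients which are scalar to leading order, so their spectral curve is a multiple rational curve. We treat the opposite, generic, case.

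The proof uses no Stokes lines. Truncations of the series (2) are local coordinates on the space of large $A$, and the $S_k$ preserve them up to a high power of $\epsilon$. Thus the $S_k$ glue these local charts into a small deformation of a domain in a torus. Hörmander's estimate removes the deformation. The invariants become holomorphic functions of polynomial growth on that domain, and (3) is their Laurent expansion.

We do not compute the numbers $c_\gamma(f)$, prove Borel summability of (2), or treat singular curves.

## 1. Birkhoff's monodromy matrix

Fix $m\ge2$, $n\ge1$, and $\rho=\operatorname{diag}(\rho_1,\dots,\rho_m)$ with $\rho_i\ne0$ and $\rho_i/\rho_j\notin\mathbb R$ for $i\neq j$. Fix the logarithms of the $\rho_i$. The *exponents* of (1) are
$$
\nu(A)=(a_1,\dots,a_{mn};\,d_1,\dots,d_m),\qquad d_j=(A_1)_{jj}/\rho_j,
$$
where the $a_i$ are the zeros of $\det A(z)$, taken with a numbering. The exponents add up to zero. We set $p=m(n+1)-1$ and write $\mathbb Z^p$, $\mathbb R^p$ for the sets of integer and real vectors of length $p+1$ with zero sum. Put $d=\operatorname{diag}(d_j)$.

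**Theorem 1.1** (Birkhoff [Bi]; see [Bo, §1]). *Equation (1) has a unique formal solution*
$$
z^{n(z-1/2)}e^{-nz}\bigl(I+\hat Y_1z^{-1}+\dots\bigr)\rho^zz^d .
$$
*It has unique meromorphic solutions $Y^l$, $Y^r$ which are holomorphic and invertible for $\Re z\ll0$, respectively $\Re z\gg0$, and have this expansion in every left, respectively right, half-plane. The matrix $P=(Y^r)^{-1}Y^l$ is a Laurent polynomial in $e^{2\pi iz}$ whose degrees are bounded independently of $A$.*

An *invariant* is a polynomial in the coefficients of $P$ and in $e^{\pm2\pi ia_i}$, $e^{\pm2\pi id_j}$ which is unchanged when $P$ is conjugated by a diagonal matrix. The only estimate on the monodromy that we need is a crude one.

**Proposition 1.2.** *The matrix $P$ depends holomorphically on $A$. If $\|A_j\|\le N^j$ for all $j$, where $N\ge1$, then $|f(A)|\le e^{C_fN}$ for every invariant $f$.*

*Proof.* Consider the Banach algebra of Laplace transforms $u(z)=\int_0^\infty e^{-tz}\hat u(t)\,dt$ with the norm $\int_0^\infty e^{-Mt}|\hat u|\,dt$. In the half-plane $\Re z\ge M$, its elements are bounded by their norms and tend to zero at infinity. The norm of $z^{-j}$ is $M^{-j}$, so $Q=z^{-n}A-\rho$ has norm $O(N/M)$ for $M\ge N$.

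We look for an off-diagonal $U$ and a diagonal $\Lambda$ such that
$$
(I+U(z+1))\Lambda(z)=(\rho+Q(z))(I+U(z)).
$$
This means that $\Lambda=\rho+\operatorname{diag}(Q+QU)$ and
$$
U(z+1)\rho-\rho U(z)=\operatorname{offdiag}(Q+QU)-U(z+1)\operatorname{diag}(Q+QU).
$$
The left side multiplies $\hat U_{ij}$ by $e^{-t}\rho_j-\rho_i$, which is bounded away from zero. For $M\ge C_1N$ with $C_1$ large, iteration gives a solution of norm $O(N/M)$. It is holomorphic in $A$ and independent of $M$. Hence $U(z)=O(N/\Re z)$, and
$$
\log(\rho^{-1}\Lambda(z))-d\log(1+z^{-1})=O\bigl(N^2/(|z|\,\Re z)\bigr).
$$
Let $u(z)$ be the sum of the left side over $z,z+1,z+2,\dots$ In $\Re z\ge C_1N$ it is $O(N)$ and tends to zero at infinity. The matrix
$$
Y=(\Gamma(z)/\sqrt{2\pi})^n\,(I+U)\,e^{-u}\rho^zz^d
$$
solves (1).

The matrix $E=(Y^r)^{-1}Y$ is entire and periodic, and $\rho^zz^dEz^{-d}\rho^{-z}\to I$ at both ends of a vertical strip. Since $\arg\rho_i-\arg\rho_j\notin2\pi\mathbb Z$ for $i\neq j$, comparison of Fourier coefficients gives $E=I$. Thus $Y=Y^r$. The solution $Y^l$ is obtained in the same way after the change $z\mapsto-z$, with $e^{\pi iz}/\Gamma(1-z)$ in place of $\Gamma(z)$.

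Take an integer $M\asymp N$ with $M\ge C_1N+1$, and let $z\in[0,1]$. By Stirling's formula,
$$
Y^r(z+M)=M^{nM}G_+M^d,\qquad Y^l(z-M)=M^{-nM}G_-M^d,
$$
where $G_\pm$ and their inverses have norm at most $e^{CN}$. Now
$$
P(z)=Y^r(z+M)^{-1}A(z+M-1)\cdots A(z-M)\,Y^l(z-M),
$$
and each of the $2M$ middle factors is $O(M^n)$. Therefore $\|M^dP(z)M^{-d}\|\le e^{C'N}$, and the same bound holds for the Fourier coefficients. ∎

Call $A$ *nonresonant* if $a_i-a_j\notin\mathbb Z$ for $i\ne j$. Call it *regular* if, in addition, no off-diagonal entry of $P$ vanishes identically.

**Lemma 1.3.** (i) *A nonresonant $A$ is determined by $\nu(A)$ and $P$.*

(ii) *If $A$ is regular, its invariants determine $P$ up to diagonal conjugation. Regular $A$ form the complement of a proper analytic subset.*

*Proof.* (i) This is the uniqueness argument of [Bo, §2]. If $A'$ has the same data, then $R=Y'^{\,l}(Y^l)^{-1}=Y'^{\,r}(Y^r)^{-1}$ tends to $I$ at infinity and satisfies $R(z+1)A(z)=A'(z)R(z)$. Continuing from the left, we see that its poles lie in the sets $a_i+\mathbb Z_{>0}$. Continuing from the right, they lie in the sets $a_i+\mathbb Z_{\le0}$. So there are no poles, and $R=I$.

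(ii) For $j>1$ pick nonzero coefficients $p_{1j}$, $p_{j1}$ of $P_{1j}$, $P_{j1}$, and put $p_{11}=1$. The products $p_{1i}\,c\,p_{j1}$, where $c$ is any coefficient of $P_{ij}$, are invariants. They determine $P$ once the $p_{1j}$ are normalized to $1$.

Finally, let $A$ be nonresonant and diagonal except for a nonzero $(i,j)$ entry. By the construction above, $P$ can differ from the monodromy matrix of the diagonal part of $A$ only in the $(i,j)$ entry. By (i) it does differ. So $P_{ij}$ is not identically zero as a function of $A$. ∎

## 2. Spectral curves and isomonodromy transformations

Let $\mathcal B$ be the set of polynomials
$$
F(x,w)=w^m+f_1(x)w^{m-1}+\dots+f_m(x),\qquad\deg f_j\le nj,
$$
with the following properties. The terms of top weight, where $x$ has weight $1$ and $w$ has weight $n$, add up to $\prod_j(w-\rho_jx^n)$. The curve $F=0$ is smooth. The zeros $a_i$ of $f_m$ are simple and numbered.

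Adding $m$ points $\infty_j$ over $x=\infty$ gives a compact curve $\Sigma$ of genus $g=(m-1)(mn-2)/2$. The set $\mathcal B$ is a connected manifold of dimension $nm(m+1)/2=g+p$. We denote its points by $b$ and use the coefficients of $F$ as local linear coordinates.

The *marked points* of $\Sigma$ are $(a_i,0)$ and $\infty_j$, and $\Sigma^\circ$ is their complement. The differential
$$
\eta=x\,dw/w-n\,dx
$$
has at most simple poles, all at the marked points. We denote its vector of residues by $\nu(b)$. If $F=\det(w-A(x))$, then $\nu(b)=\nu(A)$.

The lattice $H=H_1(\Sigma^\circ,\mathbb Z)$ has rank $r=2g+p$. Put $Z_\gamma=-\oint_\gamma\eta$ and $\mathbb T=\operatorname{Hom}(H,\mathbb C^*)$. For $X\in\mathbb T$ we have $\log|X|\in\operatorname{Hom}(H,\mathbb R)=\mathbb R^r$. Distances in $\mathbb T$ are measured in logarithmic coordinates.

**Lemma 2.1.** *The map $\beta=\dot F\mapsto\omega_\beta=\dot F\,dx/(wF_w)$ identifies $T_b\mathcal B$ with the space of differentials having at most simple poles at the marked points. The derivatives of $Z_\gamma$ and $\nu$ along $\beta$ are $-\oint_\gamma\omega_\beta$ and $\operatorname{res}\omega_\beta$. The map $b\mapsto(\Re Z,\Re\nu)\in\mathbb R^r\times\mathbb R^p$ is a local diffeomorphism.*

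*Proof.* Differentiating $x\,dw/w$ at fixed $w$ gives $\omega_\beta$. Its poles at infinity are at most simple because $\dot F=O(x^{mn-1})$ there. The map $\beta\mapsto\omega_\beta$ is injective, and both spaces have dimension $g+p$.

If the real parts of all periods and of all residues of $\omega_\beta$ vanish, then $\omega_\beta$ is holomorphic with imaginary periods, hence zero. Since $r+p=2(g+p)$, the last claim follows. ∎

Let $\mathcal A$ be the set of $A$ with $\det(w-A(x))\in\mathcal B$, modulo diagonal conjugation. Locally on $\mathcal B$ choose a square root $K^{1/2}$ of the canonical bundle of $\Sigma$. Write $\infty=\sum\infty_j$, and let $\Theta$ be the divisor of degree zero line bundles $L$ with $H^0(L\otimes K^{1/2})\neq0$.

We use the spectral correspondence [BNR], [Be]. Vector bundles $\mathcal V$ on $\mathbb P^1$ with a map $\mathcal V\to\mathcal V(n)$ of characteristic polynomial $F$ correspond to line bundles $\mathcal L$ on $\Sigma$, through $\mathcal V=x_*\mathcal L$. The line bundle of eigenvectors is $\mathcal E=\mathcal L\otimes K^{-1}(-2\infty)$. The bundle $\mathcal V$ is trivial exactly when $\mathcal L(-\infty)$ has degree $g-1$ and no sections. Thus
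$$
A\mapsto L_A=\mathcal E\otimes K^{1/2}(\infty)
$$
identifies $\mathcal A$ with the complement of $\Theta$ in the family of Jacobians over $\mathcal B$. In particular, $\mathcal A$ is a connected manifold of dimension $r$. We write $A[b,L]$ for the inverse map; it is given by abelian functions of $L$.

**Lemma 2.2.** *Let $v^*$ be the left eigenvector of $A(x)$ on $\Sigma$. If $\phi\neq0$ is a local solution of $(A-w)\phi=0$, $v^*d\phi=0$, then $\phi\sqrt{dx}$ is a holomorphic nowhere vanishing section of $L_A$.*

*Proof.* Only the ramification points of $x$ need attention. There $F_x\ne0$ and $w$ is a local coordinate; let the prime denote $d/dw$. The adjugate of $w-A$ is $vv^*$ with holomorphic nonvanishing $v$, $v^*$. The function $v^*v=F_w$ vanishes to the same order as $x'$.

Differentiate $(A-w)v=0$ and $v^*(A-w)=0$, and use each identity to compute $(v^*)'(A-w)v'$. This gives $v^*v'-(v^*)'v=O(x')$. Hence $v^*v'/v^*v-\frac12(\log x')'$ is holomorphic, and $\phi$ is $(x')^{-1/2}v$ times a unit. ∎

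These sections define a holomorphic connection $\nabla_A$ on $L_A$. We denote its monodromy by $\chi(A)\in\mathbb T$.

Let $\mathcal C_b$ be the manifold of degree zero line bundles on $\Sigma$ with a connection having at most simple poles at the marked points. Let $\mathcal C_b^\circ$ be the part where $L\notin\Theta$. By Lemma 2.1,
$$
(\beta,A)\mapsto(L_A,\nabla_A+\omega_\beta) \tag{2.1}
$$
identifies $T_b\mathcal B\times\mathcal A_b$ with $\mathcal C^\circ_b$, where $\mathcal A_b$ is the fiber over $b$.

A point of $\mathcal C_b$ is determined by its monodromy and its residues. So the monodromy map $\mathcal C_b\to\mathbb T$ is a covering with group $\mathbb Z^p$. A vector $k$ adds $k$ to the residues and replaces $L$ by $L(-D_k)$, where $D_k$ is the divisor with multiplicities $k$ at the marked points.

**Lemma 2.3.** *The monodromy map $\mathcal C_b^\circ\to\mathbb T$ is surjective.*

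*Proof.* Given $L$, put $\mathcal M=L\otimes K^{1/2}$. Choose a divisor $D$ supported at the $\infty_j$ which is maximal subject to $H^0(\mathcal M(D))=0$. Every $\mathcal M(D+\infty_j)$ then has a section, and these $m$ sections are independent.

Write $x_*\mathcal M(D)=\bigoplus\mathcal O(l_i)$. All $l_i$ are negative, and $\bigoplus\mathcal O(l_i+1)$ has $m$ independent sections. Hence all $l_i=-1$. Thus $\deg D=0$ and $L(D)\notin\Theta$. ∎

We now recall the transformations of [Bo, §2], in the language of modifications used in [AB]. Regard $A(x)$ as a map from the fiber of a bundle $\mathcal V$ at $x$ to its fiber at $x+\epsilon$, with a pole of order $n$ at infinity. Initially $\mathcal V$ is trivial. There are two kinds of operations.

- Allow sections a simple pole at $a_i$ with residue in $\ker A(a_i)$. In local frames $A$ becomes $R(x+\epsilon)A(x)R(x)^{-1}$, where $\det R=x-a_i$ and $AR^{-1}$ is holomorphic and invertible near $a_i$. So $a_i$ becomes $a_i-\epsilon$. The inverse operation keeps the sections whose value at $a_i+\epsilon$ lies in the image of $A(a_i)$.
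- Since the $\rho_j$ are distinct, $A$ is diagonal in a formal frame at infinity, whose lines are unique and depend holomorphically on $(A,\epsilon)$. Multiply the $j$th vector of this frame by $x^{\mp1}$. Then $d_j$ becomes $d_j\pm\epsilon$.

These operations are holomorphic in $(A,\epsilon)$, including at $\epsilon=0$. They commute as long as the moving zeros stay apart. At $\epsilon=0$, the operation which raises the exponent at a marked point twists $\mathcal L$ by minus that point.

**Proposition 2.4.** *Let $k\in\mathbb Z^p$ and $A_*\in\mathcal A$, with $L_{A_*}(-D_k)\notin\Theta$. For $(A,\epsilon)$ near $(A_*,0)$ there are a polynomial $\tilde A$ of the form (1) and a rational matrix $R$, holomorphic in $(A,\epsilon)$, such that*
$$
\tilde A(x)=R(x+\epsilon)A(x)R(x)^{-1},\qquad\nu(\tilde A)=\nu(A)+\epsilon k .
$$
*The finite poles of $R^{\pm1}$ lie within $O(\epsilon)$ of the $a_i$. For $\epsilon=0$ the curve is unchanged and $L_{\tilde A}=L_A(-D_k)$. For $\epsilon>0$ the monodromy matrices of $\tilde A^\epsilon$ and $A^\epsilon$ are diagonally conjugate.*

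*Proof.* Apply the operations prescribed by $k$. The resulting bundle is trivial at $(A_*,0)$, so the family of bundles is trivial near this point. Choose the trivialization so that the leading coefficient is $\rho$. For $\epsilon>0$, the matrix $R(\epsilon z)$ takes the formal solution of Theorem 1.1 to the formal solution for $\tilde A^\epsilon$, up to a constant diagonal factor on the right. It therefore does the same to $Y^l$ and $Y^r$. ∎

We write $S_kA^\epsilon=\tilde A^\epsilon$. For bounded $k,l$ and small $\epsilon$ we have $S_kS_l=S_{k+l}$ wherever the proposition applies.

## 3. Voros symbols

Let $w(x)$ be a simple nonzero eigenvalue of $A(x)$ on a simply connected domain. Put $G=x\log w-nx-\int\eta$, so that $G'=\log w$. Substituting $e^{G/\epsilon}\phi$ with $\phi=\phi_0+\epsilon\phi_1+\dots$ into $Y(x+\epsilon)=A(x)Y(x)$, we get
$$
e^{(G(x+\epsilon)-G(x))/\epsilon}\,\phi(x+\epsilon)=A(x)\phi(x). \tag{3.1}
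$$
The scalar factor is $w+\epsilon w'/2+\dots$, and it does not depend on the branch of $G$.

At order $\epsilon^j$, equation (3.1) determines $\phi_j$ up to an eigenvector. Solvability at the next order is a first order linear differential equation for the remaining component. So the solutions form a free $\mathbb C[[\epsilon]]$-module of rank one. This remains true if $A$ is perturbed by higher powers of $\epsilon$. The first solvability condition is $v^*d(w^{1/2}\phi_0)=0$.

Choose loops forming a basis of $H$ which avoid the ramification points and the fibers over the $a_i$. Along such a loop $\gamma$, the solution $\phi$ is multiplied by a series
$$
\pm\chi_\gamma(A)\exp\bigl(\epsilon v_{\gamma,1}(A)+\epsilon^2v_{\gamma,2}(A)+\dots\bigr),
$$
where the sign is the monodromy of $\sqrt{w\,dx}$. We drop the sign, define $\hat V_\gamma$ by (2), and extend multiplicatively to all of $H$. The $v_{\gamma,j}$ are holomorphic in $A$.

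Under $A\mapsto A^\epsilon$ the periods are multiplied by $\epsilon^{-1}$ and $v_j$ by $\epsilon^j$. Fix an integer $s\ge4$ and put
$$
V(A)=e^{Z}\chi(A)\exp\bigl(v_1(A)+\dots+v_s(A)\bigr)\in\mathbb T .
$$
Then $V(A^\epsilon)$ is a truncation of $\hat V(A,\epsilon)$.

**Proposition 3.1.** *In the situation of Proposition 2.4, $V(S_kA^\epsilon)=V(A^\epsilon)(1+O(\epsilon^{s}))$, uniformly for $A$ near $A_*$.*

*Proof.* Let $e^{\tilde G/\epsilon}\tilde\phi$ be the formal solution for $\tilde A$, with $\tilde G=G+O(\epsilon)$. Expand $\tilde A$ in powers of $\epsilon$. Both $R\phi$ and $e^{(\tilde G-G)/\epsilon}\tilde\phi$ are power series solutions of (3.1) with $\tilde A$ on the right. So they are proportional and have the same monodromy.

The matrix $R$ is single-valued, and $\tilde G-G$ increases by $\tilde Z_\gamma-Z_\gamma$ along $\gamma$. Hence $\hat V(\tilde A,\epsilon)/\hat V(A,\epsilon)=1$ as a power series. The ratio of the truncations is holomorphic in $(A,\epsilon)$, and it equals $1$ modulo $\epsilon^{s+1}$. ∎

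Fix $b_0\in\mathcal B$ and put $(\xi_0,\kappa_0)=(\Re Z,\Re\nu)(b_0)$. This vector is nonzero, since it determines $\nu(b_0)$ and the $a_i$ are distinct. By Lemma 2.1 and scaling, there is a curve $b[\xi,\kappa]$ with $(\Re Z,\Re\nu)=(\xi,\kappa)$ for all $(\xi,\kappa)$ in a conical neighborhood of $(\xi_0,\kappa_0)$. We carry the loops along.

Let $\Gamma$ be a smaller closed convex cone around $(\xi_0,\kappa_0)$, and write $N=|(\xi,\kappa)|$. Exhaust $\mathcal A$ by compact sets $\mathcal K_C\subset\operatorname{int}\mathcal K_{C+1}$. We say that $A$ is *$C$-near* $(\xi,\kappa)\in\Gamma$ if $A=\hat A^{1/N}$ with $\hat A\in\mathcal K_C$, and the curve of $A$ is $b[\xi',\kappa']$ with $|(\xi',\kappa')-(\xi,\kappa)|\le C$. Below, constants may depend on $C$ and $s$, and $N$ is large.

**Lemma 3.2.** *There is $C_0$, and for each $C\ge C_0$ there is $\delta>0$, with the following properties.*

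(i) *If $\log|X|=\xi$, then $X=V(A)$ for some $A$ which is $C_0$-near $(\xi,\kappa)$.*

(ii) *If $A$ is $C$-near $(\xi,\kappa)$, then $V$ has a holomorphic local inverse $\alpha$ through $A$ on the $\delta$-ball around $V(A)$, with values $(C+1)$-near $(\xi,\kappa)$. We call $\alpha$ a branch at $(\xi,\kappa)$.*

(iii) *Let $\alpha,\alpha'$ be branches at points at distance at most $C$. On the intersection of the two balls of radius $\delta/2$,*
$$
S_k\circ\alpha=\alpha'\circ h,\qquad h=\mathrm{id}+O(N^{-s}).
$$
*Here $k$ is bounded and equals $\nu\circ\alpha'-\nu\circ\alpha+o(1)$.*

*Proof.* Put $\epsilon=1/N$ and $b=b[\epsilon\xi,\epsilon\kappa]$; this curve stays in a compact set. Write $A=\hat A^\epsilon$, where $\hat A$ has curve $b+\epsilon\beta$ with bounded $\beta$. Let $y$ be local coordinates along the fibers of $\mathcal A\to\mathcal B$.

The map $e^{-Z(b)/\epsilon}V(A)$ is holomorphic in $(b,\beta,y,\epsilon)$ up to $\epsilon=0$. There it equals $\chi(\hat A)\exp(-\oint\omega_\beta)$. Under (2.1) this is the monodromy map $\mathcal C_b^\circ\to\mathbb T$, a surjective local biholomorphism. In (i), the point $e^{-Z(b)/\epsilon}X$ lies in the compact torus of unitary characters. So (i) and (ii) follow from the implicit function theorem and compactness.

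In the same coordinates $S_k$ extends holomorphically to $\epsilon=0$ wherever Proposition 2.4 applies. There it adds $k$ to the residues and, by Proposition 3.1, preserves the monodromy. So it is the deck transformation $k$.

Along any sequence with $\epsilon\to0$, pass to a subsequence on which $b$, $\alpha(X)$ and $\alpha'(X)$ converge in these coordinates. The last two limits are points of $\mathcal C_b^\circ$ with the same monodromy, so they differ by some $k$. Then $S_k\alpha(X)$ is defined and is $o(1)$-close to $\alpha'(X)$. It therefore lies in the image of $\alpha'$, and $h=V\circ S_k\circ\alpha$ is estimated by Proposition 3.1. The formula for $k$ shows that it does not depend on $X$. ∎

**Lemma 3.3.** *Let $A$ be $C$-near $(\xi,\kappa)$, where $\xi=\log|V(A)|$. Let $(\xi,\kappa')\in\Gamma$ and $|\kappa'-\kappa|\le N/2$. Then a sequence of transformations $S_k$ takes $A$ to some $A'$ which is $(C_0+1)$-near $(\xi,\kappa')$, and*
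$$
V(A')=V(A)\bigl(1+O(N^{1-s})\bigr).
$$

*Proof.* Divide the segment from $\kappa$ to $\kappa'$ into $O(N)$ steps of length at most one. At each point choose a branch centered at $V(A)$: the first through $A$, the others by Lemma 3.2(i). Apply Lemma 3.2(iii) to consecutive branches. The accumulated error is $O(N^{1-s})$, so we never leave the balls. ∎

**Lemma 3.4.** *Fix $C$ and $\delta'>0$, and let $\alpha$ be a branch at $(\xi,\kappa)$. Every ball of radius $\delta'$ in its domain contains a point $X$ with the following property. If $A'$ is $C$-near $(\xi,\kappa)$ and has the same invariants as $\alpha(X)$, then $V(A')=X(1+O(N^{-s}))$.*

*Proof.* The vector $k=\nu(A')-\nu(\alpha(X))$ belongs to a fixed finite subset of $\mathbb Z^p$. The map $\mathcal C_b\to\operatorname{Pic}^0\Sigma$ is open. So, by compactness, the ball has an open subset on which all the corresponding bundles $L(-D_k)$ stay at a fixed positive distance from $\Theta$. Choose $X$ there with $\alpha(X)$ regular. By Lemma 1.3 we have $A'=S_k\alpha(X)$, and Proposition 3.1 applies. ∎

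## 4. Asymptotics of the monodromy

For $D\subset\mathbb R^r$ put $\mathbb T_D=\{X:\log|X|\in D\}$. A *truncated cone* around $\xi_0\neq0$ is the part of an open convex cone around $\xi_0$ where $\langle\xi,\xi_0\rangle$ exceeds some constant.

**Theorem 4.1.** *Let $b_0\in\mathcal B$ and $\xi_0=\Re Z(b_0)$. There are a neighborhood $\mathcal U$ of $b_0$, a domain $D\subset\mathbb R^r$, and an algebra homomorphism $f\mapsto\Phi_f$ from invariants to holomorphic functions on $\mathbb T_D$, with the following properties.*

(a) *If $\xi_0\ne0$, then $D$ is a truncated cone around $\xi_0$. If $\xi_0=0$, then $D=\mathbb R^r$. In both cases $|\Phi_f(X)|\le e^{C_f(1+|\xi|)}$, where $\xi=\log|X|$.*

(b) *For $A\in\mathcal A$ with curve in $\mathcal U$ and small $\epsilon>0$, there is $X(A,\epsilon)\in\mathbb T_D$ such that*
$$
f(A^\epsilon)=\Phi_f\bigl(X(A,\epsilon)\bigr)\quad\text{for all invariants } f .
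$$
*The point $X(A,\epsilon)$ has the asymptotic expansion $\hat V(A,\epsilon)$ to all orders, uniformly for $A$ in compact sets.*

We need two tools. The first is Hörmander's theorem, in the form of [D, Ch. VIII, Theorem 6.1] applied to the anticanonical bundle. Let $W$ be a Stein manifold with a smooth volume form $d\mu$. Let $\lambda$ be a smooth function such that $\Omega=i\partial\bar\partial\lambda+\operatorname{Ric}(d\mu)$ is positive. If $\zeta$ is a $\bar\partial$-closed $(0,1)$-form and the right side below is finite, then $\bar\partial u=\zeta$ has a solution with
$$
\int_W|u|^2e^{-\lambda}d\mu\le\int_W|\zeta|^2_\Omega\,e^{-\lambda}d\mu. \tag{4.1}
$$
The second tool is elementary.

**Lemma 4.2.** *Let $\Phi=\sum c_\gamma X_\gamma$ be holomorphic on $\mathbb T_D$, where $D$ is a truncated cone, and let $|\Phi|\le e^{C|\xi|}$. On any smaller cone and for any $L$, the function $\Phi$ is a finite partial sum plus $O(e^{-L|\xi|})$. If $\Phi\to0$ at infinity, it is exponentially small on smaller cones.*

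*Proof.* Cauchy's inequality gives $|c_\gamma|\le e^{C|\xi|-\langle\gamma,\xi\rangle}$ for all $\xi\in D$. At a fixed $\xi$ this yields $|c_\gamma|\le C'e^{C'|\gamma|}$. Letting $\xi\to\infty$, we see that $c_\gamma\ne0$ implies $\langle\gamma,\xi\rangle\le C|\xi|$ on the cone. On a smaller cone it follows that
$$
\langle\gamma,\xi\rangle\le(C''-c|\gamma|)\,|\xi|,\qquad c>0, \tag{4.2}
$$
which bounds the tail of the series.

If $\Phi\to0$, the same argument gives $c_0=0$ and $\langle\gamma,\xi\rangle\le0$ on the cone whenever $c_\gamma\neq0$. Then (4.2) holds with $C''=0$. ∎

*Proof of Theorem 4.1.* Fix $q\ge1$ and take $s=q+r+4$. We shall cover $\mathbb T_D$ by small balls and construct on them holomorphic maps $\sigma$ to $\mathcal A$ such that
$$
\sigma=(\text{a branch})\circ(\mathrm{id}+O(N^{-q})),\qquad \sigma'=S_k\circ\sigma\ \text{ on overlaps}. \tag{4.3}
$$
The functions $f\circ\sigma$ then glue to a function $\Phi_f$. Proposition 1.2 gives the bound in (a), since we shall have $N\le C(1+|\xi|)$.

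*Step 1. A complex structure, for $\xi_0\neq0$.* For $\xi$ in a narrow cone around $\xi_0$ put $\kappa(\xi)=|\xi|\kappa_0/|\xi_0|$. Then $N\asymp|\xi|$. Cover the corresponding far part of $\mathbb T$ by balls of radius $\delta/10$ with centers $X^i$ and bounded multiplicity. Take a subordinate partition of unity $\theta_i$ with uniformly bounded derivatives.

Let $\alpha_i$ be a branch centered at $X^i$, at the point $(\xi,\kappa(\xi))$ with $\xi=\log|X^i|$. By Lemma 3.2, $S_{k_{ij}}\alpha_j=\alpha_ih_{ij}$ for neighboring centers. The $k_{ij}$ are additive, so $h_{li}h_{ij}=h_{lj}$.

For $X$ near $X^j$ define $\psi_j(X)$ as the solution $X'$ near $X$ of
$$
\sum_l\theta_l(X)\log\bigl(h_{lj}(X')/X\bigr)=0 .
$$
Then $\psi_i=h_{ij}\psi_j$, and $\psi_j=\mathrm{id}+O(N^{-s})$ together with any fixed number of derivatives. The $\psi_j$ are therefore the charts of a new complex structure $J$. The maps $\alpha_j\psi_j$ are $J$-holomorphic and are related exactly by the $S_{k_{ij}}$.

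Let $d\mu$ be the Haar measure of $\mathbb T$. Computing in these charts, we get
$$
\bar\partial\log X,\quad\partial\bar\partial\xi,\quad\operatorname{Ric}(d\mu)\ =\ O(N^{-s}), \tag{4.4}
$$
with derivatives. Consequently, a convex function of $\xi$ has Levi form at least $c\,h_{\min}-CN^{-s}|\text{gradient}|$, where $h_{\min}$ is the least eigenvalue of its Hessian.

*Step 2. Straightening $J$.* For a small fixed $c_1>0$ and large $R$ put
$$
\tau(\xi)=(R^2+|\xi|^2)^{1/2}-(1+c_1)\langle\xi,\xi_0\rangle/|\xi_0|,\qquad W=\{X:\tau<0\}.
$$
The set $W$ lies in the region of Step 1, and $|\xi|\ge cR$ on it. The gradient of $\tau$ is bounded and its Hessian is at least $cN^{-3}$. So $\tau$ is $J$-plurisubharmonic, and $|\xi|^2-\log(-\tau)$ is a strictly plurisubharmonic exhaustion. Thus $(W,J)$ is Stein.

Choose a basis $\ell_1,\dots,\ell_r$ of linear forms which are positive on the closed cone. Set
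$$
\lambda=-\frac{2q}{r}\sum_a\log\ell_a(\xi).
$$
Then $e^{-\lambda}\asymp N^{2q}$ and $\Omega\ge cN^{-2}$. By (4.1) and (4.4), the equation $\bar\partial u=\bar\partial\log X$ has a $\mathbb C^r$-valued solution with
$$
\int_W|u|^2N^{2q}d\mu\le C\int_WN^{2q+2-2s}d\mu\le C',
$$
uniformly in large $R$. Interior estimates give $|u|+|\nabla u|=O(N^{-q})$ at distance greater than $1$ from $\partial W$.

The map $X\mapsto Xe^{-u}$ is $J$-holomorphic and $C^1$-close to the identity on this subdomain, which is convex in logarithmic coordinates. So it is injective there. Its image contains $\mathbb T_D$ for a truncated cone $D$ whose opening does not depend on $q$. Composing its inverse with the maps $\alpha_j\psi_j$ gives (4.3).

*Step 3. The case $\xi_0=0$.* Given $X$, the point $(\xi,t\kappa_0)$ lies in $\Gamma$ for all integers $t\ge C(1+|\xi|)$. Choose a branch $\alpha_t$ centered at $X$ at each of these points. We have $S_{k_t}\alpha_t=\alpha_{t+1}h_t$ with $h_t=\mathrm{id}+O(t^{-s})$. Hence the limit
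$$
H_t=\lim_{t'\to\infty}h_{t'}\circ\dots\circ h_t=\mathrm{id}+O(t^{1-s})
$$
exists. The maps $\sigma_t=\alpha_tH_t^{-1}$ satisfy $\sigma_{t+1}=S_{k_t}\sigma_t$.

Let $\alpha_t'$ be branches for a nearby center, with $S_{l_t}\alpha_t=\alpha_t'g_t$. Then $g_{t+1}h_t=h_t'g_t$ and $g_t\to\mathrm{id}$. Therefore $H_t=H_t'g_t$, that is, $\sigma_t'=S_{l_t}\sigma_t$. This gives (4.3) for every large $t$, and $\Phi_f=f\circ\sigma_t$ does not depend on $t$.

*Step 4. Property (b) to order $q$.* Let the curve of $A$ be close to $b_0$, and put $\xi=\log|V(A^\epsilon)|$. By Lemma 3.3 we can move $A^\epsilon$ near $(\xi,\kappa(\xi))$ if $\xi_0\neq0$, and near $(\xi,\lfloor\epsilon^{-1}\rfloor\kappa_0)$ if $\xi_0=0$. By Lemma 3.2(iii), one more transformation brings it to the form $\sigma(X)$. The invariants have not changed, and $X=V(A^\epsilon)(1+O(\epsilon^q))$.

*Step 5. All orders.* Let $\sigma'$, $\Phi'$ be constructed with $q'>q$. The maps $\sigma'$ also satisfy (4.3) for $q$. By Lemma 3.2(iii), locally $S_k\sigma'=\sigma h$ with $h=\mathrm{id}+O(N^{-q})$. By (4.3) the local maps $h$ agree, so $h$ is globally defined and $\Phi_f'=\Phi_f\circ h$.

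If $\xi_0\ne0$, Lemma 4.2 shows that $\log(h(X)/X)$ is exponentially small on smaller cones. If $\xi_0=0$, letting $t\to\infty$ shows that $h=\mathrm{id}$. In both cases (b) holds for $\Phi$ to order $q'$. Letting $q'$ grow slowly as $\epsilon\to0$ completes the proof. ∎

If $\Phi_f=0$, then $f$ vanishes on an open subset of $\mathcal A$, hence identically. If $\xi_0=0$, the bound in (a) and Cauchy's inequality show that $\Phi_f$ is a Laurent polynomial. Together with (4.2), these remarks give the following.

**Corollary 4.3.** *After shrinking $\mathcal U$, every invariant $f\not\equiv0$ has the expansion (3). For every $L$, all but finitely many terms together contribute $O(e^{-L/\epsilon})$. Outside finitely many real hypersurfaces $\Re Z_{\gamma}=\Re Z_{\gamma'}$ in $\mathcal U$, a single term dominates:*
$$
f(A^\epsilon)\sim c_\gamma(f)\,\hat V_\gamma(A,\epsilon),\qquad c_\gamma(f)\neq0 .
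$$
*The cycle $\gamma$ depends only on $f$ and on the chamber containing the spectral curve.*

**Theorem 4.4.** (a) *Suppose that $\Re Z_\gamma(b_0)\ne0$ for all nonzero $\gamma\in H$; this holds for almost all $b_0$. Then for every $\gamma$ there are invariants $f,f'$ such that*
$$
f(A^\epsilon)/f'(A^\epsilon)\sim\hat V_\gamma(A,\epsilon)
$$
*for all $A$ with curve near $b_0$.*

(b) *Suppose that $\Re Z(b_0)=0$. Then the Laurent polynomials $\Phi_f$ generate the field of rational functions on $\mathbb T$.*

*Proof.* (a) Let $\mathcal F$ be the field generated by the $\Phi_f$. By Lemma 4.2, each nonzero element of $\mathcal F$ equals $cX_\gamma(1+O(e^{-c'|\xi|}))$ over a narrow truncated cone around $\xi_0$. The leading exponents $\gamma$ form a subgroup $H'\subset H$. It suffices to show that $H'=H$.

Choose a basis $\gamma_a$ of $H'$ and elements $g_a\in\mathcal F$ with leading terms $X_{\gamma_a}$. The $\gamma_a$ are linearly independent. So over a narrow truncated cone there is a change of coordinates $X\mapsto X'$, exponentially close to the identity, with $g_a=X'_{\gamma_a}$.

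Expand $\Phi_f$ in $X'$. Suppose that an exponent outside $H'$ occurs, and take the one with the largest $\langle\gamma,\xi_0\rangle$. The terms above it are finite in number and belong to $\mathcal F$. Subtracting them gives an element of $\mathcal F$ whose leading exponent is not in $H'$, which is absurd.

Thus all $\Phi_f$ are unchanged by $X'\mapsto tX'$ whenever the character $t$ is trivial on $H'$. If $H'\ne H$, there is such a unitary character $t\neq1$. In view of (4.3), this contradicts Lemma 3.4.

(b) The algebra of invariants is finitely generated, so the $\Phi_f$ define a morphism from $\mathbb T$ to an affine variety. Suppose that it is not birational onto its image. Then there is a ball in which every point $X$ has the same image as another point, whose distance from $X$ lies between two positive constants. For the maps $\sigma_t$ with $t$ large, this again contradicts Lemma 3.4. ∎

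**Remark 4.5.** The space $\mathcal A$ is stable under $A\mapsto A^\epsilon$ for complex $\epsilon\ne0$, so these results apply along every ray in the $\epsilon$-plane. When $\xi_0\ne0$, the functions $\Phi_f$ may be composed with any change of coordinates exponentially close to the identity. This does not affect the dominant terms.

## 5. Long-time asymptotics

For nonresonant $A$ and any $k\in\mathbb Z^p$, we now write $S_kA$ for the polynomial with exponents $\nu(A)+k$ and the same monodromy matrix, if it exists. It is unique by Lemma 1.3, and it is the transform of [Bo, Theorem 2.1] whenever that is defined. As before, we work modulo diagonal conjugation.

Let $A\in\mathcal A$ have curve $b$. By Lemma 2.1, the equations
$$
\nu(b(t))=\nu(b)+t,\qquad\Re Z(b(t))=\Re Z(b) \tag{5.1}
$$
define a unique family of curves $b(t)$ for small $t\in\mathbb R^p$. Let $\mathcal G\ni0$ be any simply connected domain to which this family extends inside $\mathcal B$. We transport $H$ and $K^{1/2}$ along the family. For $\epsilon k\in\mathcal G$ the character
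$$
\chi_k=\chi(A)\exp\frac{Z(b)-Z(b(\epsilon k))}{\epsilon}
$$
is trivial on small loops around the marked points. It therefore defines a degree zero line bundle $L_k$ on the curve $b(\epsilon k)$.

**Theorem 5.1.** *Let $A^\epsilon$ be nonresonant. Suppose that $\epsilon k$ stays in a compact subset of $\mathcal G$ and that $L_k$ stays at a positive distance from $\Theta$. Then for small $\epsilon$ the transform $S_kA^\epsilon$ exists, and*
$$
S_kA^\epsilon=\bigl(A[b(\epsilon k),L_k]+O(\epsilon)\bigr)^\epsilon .
$$

*Proof.* Join $0$ to $\epsilon k$ by a path in $\mathcal G$. Cut it into a bounded number of short pieces, and apply Lemma 3.3 to each piece. For any choice of loops we have $V=e^Z\chi\cdot(1+O(\epsilon))$. So we obtain $\hat A^\epsilon$ with the same monodromy as $A^\epsilon$, where $\hat A$ lies in a compact set and has curve $b(\epsilon k)+O(\epsilon)$, and
$$
V(\hat A^\epsilon)=e^{Z(b(\epsilon k))/\epsilon}\chi_k\,(1+O(\epsilon)).
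$$
Its exponents are $\nu(A^\epsilon)+k-l$, with a bounded $l\in\mathbb Z^p$.

In the coordinates of Lemma 3.2, $\hat A$ is a point of $\mathcal C^\circ_{b(\epsilon k)}$ with residues $-l+O(\epsilon)$ and monodromy $\chi_k(1+O(\epsilon))$. Its translate by $l$ is within $O(\epsilon)$ of the flat bundle with monodromy $\chi_k$. Since $L_k$ is away from $\Theta$, Proposition 2.4 applies to $S_l$ and gives the formula. ∎

The condition on $L_k$ is there because $A[b,L]$ has poles on $\Theta$. By Lemma 2.3, every lattice point is within a bounded distance of one which satisfies it.

We now keep the initial condition fixed. Suppose that $b_0\in\mathcal B$ has purely imaginary periods, so that $\kappa_0=\nu(b_0)$ is real. By Theorem 4.4(b), there is an invariant $f_0\not\equiv0$ such that $\Phi_{f_0}X_\gamma^{\pm1}$ has the form $\Phi_f$ for all $\gamma$ in a basis of $H$. Since $\Phi_f=0$ implies $f\equiv0$, every $A$ with $f_0(A)\ne0$ determines a unique $X\in\mathbb T$ with $f(A)=\Phi_f(X)$ for all $f$. This $X$ is a rational function of the monodromy data.

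**Theorem 5.2.** *Let $A$ be regular with $f_0(A)\ne0$. Let $k\to\infty$ in a sufficiently narrow cone around $\kappa_0$. Put*
$$
\epsilon=1/|k|,\qquad b_k=b\bigl[\epsilon\log|X|,\ \epsilon(\Re\nu(A)+k)\bigr].
$$
*Then $Xe^{-Z(b_k)/\epsilon}$ is a unitary character of the compact curve $b_k$. If its line bundle $L_k$ stays at a positive distance from $\Theta$, then $S_kA$ exists and*
$$
S_kA=\bigl(A[b_k,L_k]+O(\epsilon)\bigr)^\epsilon .
$$
*The curve $b_k$ is within $O(\epsilon)$ of $b[0,k/|k|]$, which has imaginary periods and does not depend on $A$.*

*Proof.* On a small loop around a marked point with exponent $\nu_j$, the value of $V$ is $e^{-2\pi i\nu_j}(1+O(1/N))$. Applying this to $\sigma_t(X)$ as $t\to\infty$, we see that $X$ takes the value $e^{-2\pi i\nu_j(A)}$ on that loop. Hence $\nu(b_k)=\epsilon(\nu(A)+k)$, and the first claim follows.

Take $\sigma_t(X)$ with $t=\lfloor|k|/|\kappa_0|\rfloor$, and move it near $(\log|X|,\Re\nu(A)+k)$ by Lemma 3.3. The result has the same invariants as $A$, hence the same monodromy by Lemma 1.3. Its value of $V$ is $X(1+O(\epsilon))$. We finish as in the last paragraph of the previous proof. ∎

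**Remark 5.3.** Curves with imaginary periods exist for all $m$ and $n$. Let the $\rho_j$ be the $m$th roots of unity, and let the $a_i$ be real and distinct. The curve $w^m=\prod_i(x-a_i)$ is smooth, and
$$
\Re\int\eta=\frac1m\sum_ia_i\log|x-a_i|
$$
is single-valued on it. Lemma 2.1 only requires the $\rho_j$ to be distinct and nonzero. By the implicit function theorem, Theorems 4.4(b) and 5.2 therefore apply to a nonempty open set of pairs $(\rho,\kappa_0)$. We do not know whether this set is dense.

## 6. Fuchsian systems

Fix distinct points $x_1,\dots,x_n$, $n\ge2$, and consider
$$
\frac{dY}{dx}=B(x)Y,\qquad B(x)=\sum_{i=1}^n\frac{B_i}{x-x_i},\qquad B^\epsilon=B/\epsilon, \tag{6.1}
$$
modulo conjugation by $GL(m,\mathbb C)$. Put $\Pi(x)=\prod_i(x-x_i)$ and $F=\det(w-\Pi B)$, so that $\deg f_j\le(n-1)j$.

Now $\mathcal B$ consists of the smooth curves of this form which are unramified over $x_1,\dots,x_n,\infty$. The $p+1=m(n+1)$ points in these fibers are marked and numbered. We put $\eta=-w\,dx/\Pi$ and define $Z$ and $\nu$ by the same formulas as before.

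The invariants are the polynomials in the traces of elements of the monodromy group and in $e^{\pm2\pi i\nu_j}$. A system is *nonresonant* if no two exponents at the same pole differ by an integer. It is *regular* if its monodromy is also irreducible. The $S_k$ are the Schlesinger transformations [JM].

**Theorem 6.1.** *Theorems 4.1, 4.4, 5.1, 5.2 and Corollary 4.3 hold for the systems (6.1).*

*Proof.* The arguments from Lemma 3.2 onward use only Proposition 1.2, Lemma 1.3, the statements of §2, and Proposition 3.1. We check these.

The monodromy is holomorphic in $B$. It is bounded by $e^{CN}$ when $\|B_i\|\le N$, by Gronwall's inequality. This replaces Proposition 1.2.

If two nonresonant systems have the same exponents and monodromy, the ratio of their fundamental matrices is holomorphic on $\mathbb P^1$, hence constant. An irreducible representation is determined by its traces. The monodromy is irreducible if no nonempty proper subfamily of the exponents has an integer sum. This gives Lemma 1.3.

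In Lemma 2.1 we now have $\omega_\beta=\dot F\,dx/(\Pi F_w)$. It has at most simple poles at the marked points, and
$$
\dim\mathcal B=\sum_{j=1}^m\bigl((n-1)j+1\bigr)=g+p,\qquad g=\tfrac12(m-1)(mn-m-2).
$$
The space $\mathcal B$ is connected, being Zariski open in an affine bundle over the space of exponents. The spectral correspondence and Lemmas 2.2 and 2.3 apply without change to the polynomial matrix $\Pi B$.

Consider a pole of $\epsilon\,dY/dx=BY$, with local coordinate $t$. The system can be diagonalized there to any fixed order in $t$, holomorphically in $(B,\epsilon)$ for small $\epsilon$. Indeed, the denominators of the recursion are $\nu_i-\nu_j+l\epsilon$ with $i\ne j$ and bounded $l$. Multiplying one vector of this frame by $t$ raises its exponent by $\epsilon$, and at $\epsilon=0$ it twists $\mathcal L$ by minus the corresponding marked point. These operations commute and preserve the monodromy. So Proposition 2.4 holds with
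$$
\tilde B=RBR^{-1}+\epsilon R'R^{-1},
$$
the finite poles of $R^{\pm1}$ being the $x_i$.

Finally, the formal solutions are $e^{G/\epsilon}\phi$ with $G=-\int\eta$, and (3.1) becomes $\epsilon\phi'=(B-w/\Pi)\phi$. Its first solvability condition is $v^*d\phi_0=0$. With loops avoiding the poles and the ramification points, the definition of $\hat V$ and the proof of Proposition 3.1 are the same as before. ∎
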